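\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\Sy}{\mathbb S}
\newcommand{\D}{\mathbf D}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{\mathscr L}
\newcommand{\cP}{\mathscr P}
\newcommand{\cM}{\mathscr M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\sd}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dirac}{\boldsymbol\delta}
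\newcommand{\1}{\mathbf 1}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{Harnack estimates for nondivergence H\"ormander equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove weak and strong Harnack inequalities and interior H\"older estimates for
\[
 X_0u+\sum_{i,j=1}^m a_{ij}X_iX_ju+\sum_{i=1}^m b_iX_iu+cu=f,
\]
where $X_0,\dots,X_m$ are arbitrary smooth vector fields satisfying H\"ormander's condition, the coefficients are bounded and measurable, and $a$ is uniformly elliptic. This extends the recent kinetic theorem of Hao and Zhang and covers all Carnot groups. The main tool is a Krylov-type estimate with a determinant weight, whose Lebesgue exponent does not depend on the ellipticity. This is new even for kinetic equations. We also show that such an exponent is at least $6$ for the one-dimensional kinetic equation, which disproves a conjecture of Loher, Mooney and Mouhot, and that it exceeds the homogeneous dimension in the first Heisenberg group.
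\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The Krylov--Safonov theorem \cite{KS} gives the Harnack inequality for uniformly elliptic and parabolic equations in nondivergence form with measurable coefficients. It rests on the Aleksandrov--Bakelman--Pucci (ABP) estimate, or on its probabilistic counterpart, Krylov's estimate \cite{Krylov}. In these estimates the Lebesgue exponent depends only on the dimension, and the nondegeneracy of the diffusion is measured by its determinant.

This paper concerns the same questions for operators
\[
 X_0+\sum_{i,j=1}^m a_{ij}(x)X_iX_j
\]
built on vector fields that satisfy H\"ormander's bracket condition \cite{Hormander}. There are two basic examples. The kinetic operator on $\R^{1+2d}$ corresponds to
\begin{equation}\label{kin}
 X_0=\partial_t+v\cdot\nabla_x,\qquad X_i=\partial_{v_i},\quad i=1,\dots,d,
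\end{equation}
and the first Heisenberg group corresponds to
\begin{equation}\label{heis}
 X_0=0,\qquad X_1=\partial_1-\tfrac{x_2}2\partial_3,\qquad X_2=\partial_2+\tfrac{x_1}2\partial_3 .
\end{equation}

Harnack inequalities for smooth or H\"older coefficients can be found in \cite{Bony,BBLU,KP}. For measurable coefficients, they were obtained under a restriction on the ellipticity ratio by Guti\'errez and Tournier \cite{GT} in the Heisenberg group and by Abedin and Tralli \cite{AT} for Kolmogorov operators. Montanari \cite{Montanari} treated Grushin vector fields, and Zhu \cite{Zhu} proved H\"older estimates for the stationary one-dimensional kinetic equation. The main obstacle in general has been the lack of an ABP estimate. Danielli, Garofalo and Nhieu \cite{DGN} showed that in groups of Heisenberg type no exponent below the homogeneous dimension works for all ellipticity ratios, which made that dimension the natural candidate.

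The kinetic case, conjectured by Silvestre \cite{Silvestre}, was settled recently. Hao and Zhang \cite{HZ} proved a Krylov estimate, Harnack inequalities and H\"older estimates for \eqref{kin}. A similar proof of the kinetic ABP estimate, found by an AI model, is presented by Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu \cite{six}. Both arguments smooth the adjoint solution with a Gaussian adapted to the linear transport, and both give an exponent that tends to infinity with the ellipticity ratio. Loher, Mooney and Mouhot \cite{LMM} obtained every exponent $p>2d+1$ when $a=a(t,v)$, and every $p>4$ when $d=1$ and $a=a(x,v)$. For general $a(t,x,v)$ they observed that no $p<4d$ works for all ratios, and they conjectured that the critical exponent is always below $4d$ \cite[Conjecture~1.3(c)]{LMM}.

We prove the Krylov--Safonov theorem for every H\"ormander system, with an ABP exponent independent of the ellipticity. As far as we know, the first assertion is new already for \eqref{heis}, and the second already for \eqref{kin}. We also show that neither of the two candidate exponents above is correct in general.

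\subsection{Main results}

Let $X=(X_0,\dots,X_m)$, $m\ge1$, be smooth vector fields on an open set $\Omega\subset\R^n$. Give $X_0$ weight $2$ and the other fields weight $1$. We assume that, for some integer $s\ge2$,
\begin{equation}\label{H}
 \text{the iterated commutators of weight at most $s$ span $\R^n$ at each point of $\Omega$.}\tag{H}
\end{equation}
The fields themselves count as commutators, and $X_0=0$ is allowed. Write
\[
 \nabla_Xu:=(X_iu)_{i=1}^m,\qquad \nabla_X^2u:=\tfrac12(X_iX_ju+X_jX_iu)_{i,j=1}^m,
\]
and
\[
 \cL_{a,b,c}u:=X_0u+a:\nabla_X^2u+b\cdot\nabla_Xu+cu .
\]
The coefficients are Borel measurable, $a$ is symmetric, and for fixed $0<\lambda\le\Lambda$ and $\hbar\ge0$,
\begin{equation}\label{ell}
 \lambda I\preceq a\preceq\Lambda I,\qquad |b|,|c|\le\hbar .
\end{equation}
Put $\Theta:=(m,s,\lambda,\Lambda)$. Let $\cP^-u$ and $\cP^+u$ be the pointwise infimum and supremum of $\cL_{a,b,0}u$ over all $a,b$ as in \eqref{ell}.

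We use two notions of solution. A real-valued lower semicontinuous function $u$ is a \emph{viscosity supersolution} with source $f\in C(\Omega)$ if
\[
 \cP^-\phi(x)\le\hbar|u(x)|+|f(x)|
\]
whenever $\phi$ is smooth and $u-\phi$ has a local minimum at $x$. It is a \emph{viscosity solution} if both $u$ and $-u$ are supersolutions. This notion also covers fully nonlinear equations. A continuous function $u$ is a \emph{strong supersolution} (\emph{strong solution}) with source $f\in L^p(\Omega)$ if $\cL_{a,b,c}u\le f$ (respectively $=f$) almost everywhere and, on each $\Omega'\Subset\Omega$, $u$ is a uniform limit of smooth functions $u_k$ such that $X_0u_k$, $\nabla_Xu_k$ and $\nabla_X^2u_k$ converge in $L^p(\Omega')$. By mollification, the strong solutions and supersolutions of \cite{HZ} are of this type.

A path is \emph{admissible} if it consists of finitely many forward integral arcs of $X_0,\pm X_1,\dots,\pm X_m$. Let $\cA(x)$ be the closure in $\Omega$ of the set of endpoints of admissible paths in $\Omega$ that start at $x$.

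\begin{theorem}\label{main}
Assume \eqref{H} and \eqref{ell}. There are exponents $p=p(m,s)<\infty$ and $p_0,\alpha\in(0,1)$, the last two depending only on $\Theta$, with the following property. Let $K,K_-,K_+\subset\Omega$ be nonempty compact sets such that $K_+$ lies in the interior of $\cA(x)$ for every $x\in K_-$. Then there are $C,r_*>0$, depending only on $\Theta,\hbar,X,\Omega$ and these sets, such that the following hold in both the viscosity and the strong sense.
\begin{itemize}
\item[(i)] (Weak Harnack inequality) Every nonnegative supersolution in $\Omega$ with source $f$ satisfies
\[
 \Big(\int_{K_+}u^{p_0}\Big)^{1/p_0}\le C\Big(\inf_{K_-}u+\|f\|_{L^p(\Omega)}\Big).
\]
\item[(ii)] (Strong Harnack inequality) Every nonnegative solution in $\Omega$ with source $f$ satisfies
\[
 \sup_{K_+}u\le C\Big(\inf_{K_-}u+\|f\|_{L^p(\Omega)}\Big).
\]
\item[(iii)] (Interior H\"older estimate) Every solution in $\Omega$ with source $f$ satisfies
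\[
 |u(x)-u(y)|\le C|x-y|^\alpha\big(\|u\|_{L^\infty(\Omega)}+\|f\|_{L^p(\Omega)}\big),\qquad x,y\in K.
\]
\item[(iv)] (Scale-invariant form) Let $X_0=0$, and let $B_{\rm cc}$ denote Carnot--Carath\'eodory balls. For $x\in K$ and $r\le r_*$, every nonnegative solution in $B_{\rm cc}(x,2r)$ with source $0$ satisfies
\[
 \sup_{B_{\rm cc}(x,r)}u\le C\inf_{B_{\rm cc}(x,r)}u .
\]
\end{itemize}
\end{theorem}

For \eqref{kin}, three arcs join any point to any later point. Thus the condition on $K_\pm$ holds whenever $K_-$ is strictly earlier than $K_+$ and $\Omega$ is large enough, and Theorem~\ref{main} contains \cite[Theorem~1.1]{HZ}. If $X_1,\dots,X_m$ alone satisfy the bracket condition and $\Omega$ is connected, then $\cA(x)=\Omega$ and the condition always holds.

To state the estimate behind Theorem~\ref{main}, define
\[
 \D_X\varphi:=\begin{pmatrix}X_0\varphi&0\\0&\nabla_X^2\varphi\end{pmatrix},
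 \qquad \cM(S):=(\det S)^{\frac1{m+1}}\quad\text{for }S\succeq0 .
\]

\begin{theorem}[Krylov-type estimate]\label{krylov}
Assume \eqref{H} and let $K\subset\Omega$ be compact. With the same $p=p(m,s)$, there is $C=C(X,\Omega,K)$ such that the following hold.
\begin{itemize}
\item[(i)] For $f\in C(\Omega)\cap L^p(\Omega)$ and $F:=C\|f\|_{L^p(\Omega)}$, there is $\varphi\in C_c^\infty(\Omega)$ with
\begin{equation}\label{MA}
 |\varphi|+|\nabla_X\varphi|\le F,\quad FI+\D_X\varphi\succeq0\quad\text{in }\Omega,\qquad
 \cM(FI+\D_X\varphi)\ge|f|\quad\text{on }K.
\end{equation}
\item[(ii)] Let $Z$ be a continuous adapted process in $\Omega$, and let $\mathbf A_t\succeq0$ and $\boldsymbol\beta_t$ be progressively measurable and locally integrable. Suppose that $\varphi(Z_t)-\int_0^t\cL_{\mathbf A_r,\boldsymbol\beta_r,0}\varphi(Z_r)\dd r$ is a local martingale for all $\varphi\in C_c^\infty(\Omega)$. Then, for every Borel $f\ge0$ vanishing outside $K$ and every stopping time $\tau$ for which the last expectation below is finite,
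\[
 \E\int_0^\tau(\det\mathbf A_t)^{\frac1{m+1}}f(Z_t)\dd t
 \le C\|f\|_{L^p}\Big(1+\E\int_0^\tau\big(1+\tr\mathbf A_t+|\boldsymbol\beta_t|\big)\dd t\Big).
\]
\end{itemize}
\end{theorem}

No ellipticity bound is assumed here. Remark~\ref{rem:abp} deduces the ABP estimate, and the global kinetic estimate of \cite{HZ} with $p=p(d)$. Our last result bounds any such exponent from below.

\begin{theorem}\label{lower}
Let $D\subset\R^3$ be nonempty, bounded and open. Consider either
\begin{itemize}
\item[(i)] the kinetic system \eqref{kin} with $d=1$, and $1<p<6$; or
\item[(ii)] the Heisenberg system \eqref{heis}, and $1<p<(7+4\sqrt3)/3=4.64\ldots$
\end{itemize}
Then there are $0<\lambda<\Lambda$, smooth coefficients $\lambda I\preceq a_k\preceq\Lambda I$, and nonnegative $f_k\in C_c^\infty(D)$ and $u_k\in C^\infty(\overline D)$ such that
\[
 \cL_{a_k,0,0}u_k=-f_k,\qquad \|f_k\|_{L^p}=1,\qquad \sup_Du_k-\sup_{\partial D}u_k\to\infty .
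\]
\end{theorem}

Part (i) disproves \cite[Conjecture~1.3(c)]{LMM} for $d=1$. Part (ii) shows that the ABP estimate fails at the homogeneous dimension $4$ of the Heisenberg group. We do not determine the best exponent in Theorem~\ref{krylov}. Also, one compactness argument makes $p_0$, $\alpha$ and the constants of Theorem~\ref{main} ineffective.

We now outline the proof of \eqref{MA}. Suppose that $I+\D_X\varphi$ should have large determinant on a small set $E$. Cover $E$ by Whitney balls. A first correction raises the trace of $I+\D_X\varphi$ on these balls, and hence multiplies the determinant by a fixed factor. On each ball we then replace the vector fields by linear combinations for which the new matrix is again the identity, and we repeat. For free vector fields this change is induced by an automorphism of the model group, so every step gains the same factor. The general case follows by the lifting theorem of Rothschild and Stein \cite{RS}.

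The first correction is obtained by duality; adjoint solutions are also the starting point of \cite{FS,HZ,six}. The way we combine positivity with a weak-type $(1,1)$ bound comes from De Philippis and Rindler \cite{DR}. See \cite{DMMPR} for a version in Carnot groups and \cite{ADHRS} for higher integrability in narrow cones. The passage to the Harnack inequality follows the usual scheme of critical density, double ball and covering \cite{KS,DGL}. The double-ball estimate, known in step-two Carnot groups \cite{Tralli}, is deduced here from a strong minimum principle in the spirit of \cite{Bony,BG}. The proof of Theorem~\ref{lower} superposes oscillations at separated scales, as in the convex integration examples of \cite{AFS}.

\subsection{Organization of the paper}

Section~\ref{sec:flat} introduces a class of free systems that is stable under the renormalization just described. Section~\ref{sec:krylov} proves Theorem~\ref{krylov}. Section~\ref{sec:harnack} proves the Harnack and H\"older estimates in this class, and Section~\ref{sec:main} deduces Theorem~\ref{main}. Section~\ref{sec:lower} contains the counterexamples. The appendix treats singular integrals and the propagation of zeros.

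\subsection{Notation}

Let $\Sy$ be the space of symmetric block diagonal matrices $\diag(g_0,g')$, where $g_0\in\R$ and $g'$ is $m\times m$. We use the Frobenius product $A:B$ and norm $|A|$, and $A^\circ$ is the trace-free part of $A$. On nonnegative matrices, $\cM$ is concave, increasing and homogeneous of degree one. For positive definite $g\in\Sy$, define a new system $X^g$ by
\[
 X_0^g:=g_0^2X_0,\qquad X_i^g:=\sum_{j=1}^m g'_{ij}X_j,
 \qquad\text{so that}\qquad \D_{X^g}\varphi=g\,(\D_X\varphi)\,g .
\]
For a number $\sigma>0$ we write $X^\sigma:=X^{\sigma I}$.

Grade the free Lie algebra on $Y_0,\dots,Y_m$ by weight, and let $\g$ be its quotient by the layers of weight greater than $s$. We identify $\g$ with the sum of the remaining layers and, through the exponential map, with its simply connected group $G$. Fix a Euclidean norm on $\g\cong\R^N$ for which the layers are orthogonal and $|Y_i|=1$, and let $\B$ be the open unit ball. The dilation $\delta_r$ multiplies the layer of weight $k$ by $r^k$, and $\det\delta_r=r^Q$ with $Q\ge3$. For $v\in\g$, let $Y_v$ be the corresponding left-invariant field on $G$, and let $X_v$ be the field obtained by substituting $X_i$ for $Y_i$ in $v$. Finally,
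\[
 \Phi_{z,r}(\xi):=\exp(X_{\delta_r\xi})z,\qquad \xi\in\g .
\]

\section{Free vector fields and their renormalization}\label{sec:flat}

In this section and in Subsections~\ref{ss:one} and~\ref{ss:iter}, constants depend only on $m$ and $s$ unless indicated by a subscript. The small number $\varepsilon_0=\varepsilon_0(m,s)$ below is fixed in Lemma~\ref{one}. All other constants are uniform for small $\varepsilon_0$.

\subsection{Flat systems}

\begin{definition}
A smooth system $X$ on $\R^N$ is \emph{flat} if all $X_v$ are complete and, for all $z\in\R^N$ and $0<r\le1$, the map $\Phi_{z,r}$ is a diffeomorphism of $\B$ onto an open set with
\begin{equation}\label{flat}
 \|\Phi_{z,r}^*X_{\delta_rv}-Y_v\|_{C^1(\B)}\le\varepsilon_0r|v|,\qquad v\in\g .
\end{equation}
\end{definition}

A flat system is \emph{free}, meaning that $v\mapsto X_v(z)$ is a linear isomorphism for each $z$. For a flat system, $|E|$, $\mathrm dz$ and $L^p$ refer to the smooth volume for which these isomorphisms preserve measure. Let $\sd(z,y)$ be the infimum of all $r>0$ such that $z$ and $y$ are joined by a path with
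\[
 \dot z(t)=X_{\delta_rv(t)}(z(t)),\qquad |v(t)|\le1,\quad 0\le t\le1,
\]
where $v$ is measurable. The triangle inequality follows from $|\delta_\theta v|\le\theta|v|$ for $\theta\le1$. Open $\sd$-balls are written $B(z,r)$. For $h\in C_c^\infty(\B)$, put $h^r(z,y):=h(\xi)$ if $y=\Phi_{z,r}(\xi)$ with $\xi\in\B$, and $h^r(z,y):=0$ otherwise. This is a smooth function of $(z,y)$.

\begin{lemma}\label{geom}
There is $c_0\in(0,1)$ such that the following hold for every flat system and every chart $\Phi=\Phi_{z,r}$ with $0<r\le1$.
\begin{itemize}
\item[(a)] $y=\Phi_{z,r}(\xi)$ if and only if $z=\Phi_{y,r}(-\xi)$. The volume in the chart is $r^Q(1+O(\varepsilon_0r))\dd\xi$.
\item[(b)] The function $h^r$ is $C_h/r$-Lipschitz for $\sd$ in each variable. With derivatives taken in $y$,
\[
 r|\nabla_Xh^r|\le C_h,\qquad |r^2\D_Xh^r-(\D_Yh)^r|\le C_h\varepsilon_0r .
\]
\item[(c)] $\Phi(\B)\subset B(z,r)$, and $B(\Phi(\xi),c_0r)\subset\Phi(\frac12\B)$ for $|\xi|\le\frac14$. Moreover,
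\[
 c_0|\xi-\xi'|\le r^{-1}\sd(\Phi(\xi),\Phi(\xi'))\le C|\xi-\xi'|^{1/s},\qquad \xi,\xi'\in\tfrac12\B .
\]
\end{itemize}
In particular, $\sd$ is a metric inducing the usual topology, and balls of radius $r\le c_0$ are relatively compact with volume comparable to $r^Q$.
\end{lemma}

\begin{proof}
The first claim in (a) is clear. The second follows from \eqref{flat}, because Lebesgue measure is a Haar measure on $G$. The derivative bounds in (b) also follow from \eqref{flat}, as does the bound $|X_{\delta_{r'}v}h^r|\le C_hr'/r$ for $r'\le r$ and $|v|\le1$. Integration along paths gives the Lipschitz bound in $y$, and (a) gives it in $z$.

The first inclusion in (c) follows by taking constant controls. For the second, apply (b) to a function supported in $\frac12\B$ and equal to $1$ on $\frac14\B$. For the lower bound on $\sd$, apply (b) to truncated coordinate functions. Finally, the image of the segment $[\xi,\xi']$ has velocity $X_{\delta_rv(t)}$ with $|v(t)|\le C|\xi-\xi'|$, which gives the upper bound.
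\end{proof}

\begin{lemma}[Renormalization]\label{renorm}
Let $X$ be flat. For $\sigma\le1$, the system $X^\sigma$ is flat, with distance $\sd/\sigma$ and volume $\sigma^{-Q}|\cdot|$. Moreover, there is $\sigma_0>0$ such that $X^{\sigma g}$ is flat whenever $\sigma\le\sigma_0$ and $\frac12I\preceq g\preceq2I$. Its volume is at most $C\sigma^{-Q}|\cdot|$.
\end{lemma}

\begin{proof}
Let $T_g$ be the graded automorphism of the free Lie algebra that sends $Y_i$ to $Y_i^g$. It induces an automorphism of $G$, and $X_v^g=X_{T_gv}$ and $T_{\sigma g}=\delta_\sigma T_g$. This gives the claims on $X^\sigma$ and on the volumes.

Fix $\sigma_1$ such that $T:=T_{\sigma_1g}$ maps $\B$ into itself for all $g$ as above, and put $r':=r\sigma/\sigma_1$. The chart of $X^{\sigma g}$ at $(z,r)$ is $\Phi_{z,r'}\circ T$, and $X^{\sigma g}_{\delta_rv}=X_{\delta_{r'}Tv}$. Since $T^*Y_{Tv}=Y_v$, the left side of \eqref{flat} for $X^{\sigma g}$ is at most $C\varepsilon_0r'|v|$. This is at most $\varepsilon_0r|v|$ for small $\sigma$.
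\end{proof}

\subsection{Lifting and covering}

We use two theorems of Rothschild and Stein \cite{RS}; detailed proofs with a field of weight $2$ are in \cite[Sections~1 and~2]{BBP}. The \emph{lifting theorem} says that, near any point, a system satisfying \eqref{H} becomes free after adding variables $x'\in\R^{N-n}$ and suitable smooth terms $\sum_lc_{il}(x,x')\partial_{x'_l}$ to the $X_i$. The \emph{approximation theorem}, in rescaled form, concerns a smooth free system. It says that, uniformly for $z$ in a compact set and for small $r$, the map $\Phi_{z,r}$ is a diffeomorphism on $\B$ and $\Phi_{z,r}^*X_{\delta_rv}-Y_v=O(r|v|)$ in every $C^k(\B)$.

\begin{lemma}[Flat lifting]\label{lift}
Assume \eqref{H} and let $x_0\in\Omega$. For every small $\sigma>0$ there are a flat system $\widetilde X$ and coordinates $(x,x')\in U\times U'$ on an open subset of $\R^N$ in which
\begin{equation}\label{lifted}
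 \widetilde X_i=X_i^\sigma+\sum_lc_{il}(x,x')\partial_{x'_l}.
\end{equation}
Here $U\Subset\Omega$ and $U'$ are balls centered at $x_0$ and $0$, and the volume of $\widetilde X$ on $U\times U'$ is comparable to $\mathrm dx\dd x'$, with constants depending on $X,x_0,\sigma$.
\end{lemma}

\begin{proof}
Let $\widehat X$ be a free lifting near $z_0=(x_0,0)$. Choose $\chi\in C_c^\infty(\B)$ equal to $1$ near $0$. For a small fixed $r$, define a system on $G$ by
\[
 X':=Y+\chi\,(\Phi_{z_0,r}^*\widehat X^r-Y).
\]
It is free by the approximation theorem. It equals $Y$ outside a compact set, so the fields $X'_v$ are complete. Far from that set its charts are $\xi\mapsto z\cdot\delta_r\xi$, and the left side of \eqref{flat} vanishes. Hence the approximation theorem for $X'$ holds uniformly on $\R^N$. It follows that $\widetilde X:=(X')^{\sigma/r}$ is flat for small $\sigma$. The chart $\Phi_{z_0,r}$ provides the coordinates near $0$.
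\end{proof}

\begin{lemma}[Whitney covering]\label{cover}
For $\eta\in(0,\frac12)$ there is $c_\eta>0$ with the following property. Let $X$ be flat, let $0<\tau\le c_\eta$, and let $E$ be nonempty and compact with $|E|<c_\eta\tau$. Then there are finitely many balls $B_j=B(z_j,r_j)$ such that
\begin{equation}\label{small}
 r_j\le\eta c_0,\qquad \Big|\bigcup_jB(z_j,r_j/\eta)\Big|\le\eta,
\end{equation}
and $|E\cap\overline B_j|\le\tau(2r_j/\eta)^Q$. There are also nonnegative $\chi_j\in C_c^\infty(B_j)$ with
\[
 \1_E\le\sum_j\chi_j\le1,\qquad \sum_j\1_{B_j}\le C,\qquad r_j|\nabla_X\chi_j|+r_j^2|\D_X\chi_j|\le C .
\]
\end{lemma}

\begin{proof}
Take an open set $E'\supset E$ with $|E'|<c_\eta\tau$. Let $O$ be the union of all balls $B(z,r)$ with $r\le c_0/5$ and $|E'\cap B(z,r)|>\tau r^Q$. Vitali's lemma gives $|O|\le Cc_\eta$. For small $c_\eta$ we therefore have $E\subset O$, $|O|\le\eta$ and $\varrho:=\sd(\cdot,O^c)\le c_0/10$.

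Choose a maximal family of points $z_j\in E$ such that the balls $B(z_j,c_0r_j/4)$, with $r_j:=\eta\varrho(z_j)$, are disjoint. The family is finite because $E$ is compact. Since $\varrho$ is $1$-Lipschitz, the balls $B(z_j,c_0r_j)$ cover $E$, and $r_i\le3r_j$ whenever $B_i$ meets $B_j$. By comparing volumes, each $B_j$ meets a bounded number of the others. The ball $B(z_j,r_j/\eta)$ lies in $O$, while $B(z_j,2r_j/\eta)$ does not. This gives both volume bounds.

Finally, take $h\in C_c^\infty(\B)$ with $0\le h\le1$ and $h=1$ on $\frac12\B$. Put $\vartheta_j:=h^{r_j}(z_j,\cdot)$ and $\chi_j:=\vartheta_j\prod_{i<j}(1-\vartheta_i)$, and use Lemma~\ref{geom}.
\end{proof}

\section{A Krylov-type estimate for H\"ormander vector fields}\label{sec:krylov}

In this section we construct the barrier \eqref{MA}, first for flat systems and then in general.

\subsection{A one-step barrier}\label{ss:one}

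Put $\ell:=c_0/2$. For $h\in C_c^\infty(\delta_\ell\B)$ and $k\ge0$, write
\[
 h_k(z,y):=2^{kQ}h^{2^{-k}}(z,y).
\]
This kernel vanishes when $\sd(z,y)\ge\ell2^{-k}$. By Lemma~\ref{geom}(a), its integral in either variable is $\int h+O_h(\varepsilon_02^{-k})$.

\begin{lemma}\label{one}
If $\varepsilon_0$ and $\eta\in(0,\frac12)$ are small enough, the following holds. Let $X$ be flat, and let $B_1,\dots,B_J$ be balls satisfying \eqref{small}. Then there are $\psi\in C_c^\infty(\R^N)$ and trace-free $H_j\in\Sy$ such that
\begin{equation}\label{constraints}
 |\psi|+|\nabla_X\psi|\le1,\qquad |H_j|\le1,
\end{equation}
and
\[
 \D_X\psi\succeq-I\quad\text{in }\R^N,\qquad \D_X\psi\succeq\eta I+H_j\quad\text{in }B_j .
\]
\end{lemma}

\begin{proof}
Suppose not. We divide the argument into three steps.

\medskip\noindent\textbf{Step 1: separation.}
In the Banach space $C_0(\R^N;\Sy)\times\prod_{j\ge1}C(\overline B_j;\Sy)$, consider the convex set of all tuples $(\D_X\psi,(\D_X\psi-H_j)_j)$ with $\psi$ and trace-free $H_j$ as in \eqref{constraints}. It is disjoint from the open convex set of tuples $(F_0,(F_j)_j)$ with $F_0\succ-I$ and $F_j\succ\eta I$ pointwise.

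The Hahn--Banach theorem gives a separating functional, that is, $\Sy$-valued measures $\mm_0$ on $\R^N$ and $\mm_j$ on $\overline B_j$, not all zero. They are nonnegative definite, because the functional is bounded below on the second set. Put $\mm:=\sum_{j\ge0}\mm_j$ and $M_j:=\mm_j(\R^N)$, and normalize so that $\tr\mm(\R^N)=1$. Separation gives
\[
 \int\D_X\psi:\mathrm d\mm-\sum_{j\ge1}H_j:M_j\le\eta-\tr M_0 .
\]
Optimizing in $\psi$ and $H_j$, we obtain, for all $\psi\in C_c^\infty(\R^N)$,
\begin{equation}\label{dual}
 \Big|\int\D_X\psi:\mathrm d\mm\Big|\le\eta\sup(|\psi|+|\nabla_X\psi|),
 \qquad \tr M_0+\sum_{j\ge1}|M_j^\circ|\le\eta .
\end{equation}
Write $\mm=\mu I+\mm^\circ$. Then $\mu\ge0$ has mass $1/(m+1)$.

\medskip\noindent\textbf{Step 2: a representation of $\mu$.}
The operator $L:=\tr\D_Y=Y_0+\sum_{i\ge1}Y_i^2$ and its transpose are hypoelliptic, and $Q>2$. By Folland's theorem \cite[Theorem~2.1]{Folland}, there is $\Gamma$, smooth away from $0$ and homogeneous of degree $2-Q$, with $L\Gamma=\dirac_0$. Take $\zeta\in C_c^\infty(\delta_\ell\B)$ equal to $1$ near $0$, and put
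\[
 \phi:=\dirac_0-L(\zeta\Gamma),\qquad \gamma:=(\zeta-\zeta\circ\delta_2)\Gamma .
\]
Both functions belong to $C_c^\infty(\delta_\ell\B)$, and
\[
 \int\phi=1,\qquad \int\D_Y\gamma=0,\qquad L\gamma=2^Q\phi\circ\delta_2-\phi .
\]
In particular, $(L\gamma)_k=\phi_{k+1}-\phi_k$. Fix $k_0$ with $2^{-k_0}\le\min_jr_j$, and define
\[
 P_k\mu(z):=\int\phi_k(z,y)\,\mu(\mathrm dy),\qquad
 T\nu(z):=\sum_{0\le k<k_0}\int(\D_Y\gamma)_k(z,y):\nu(\mathrm dy).
\]

Let $\psi_z:=\sum_{0\le k<k_0}4^{-k}\gamma_k(z,\cdot)$. If $\omega$ is compactly supported with $|\omega|\le1$, then $\psi:=\int\omega(z)\psi_z\dd z$ satisfies $|\psi|+|\nabla_X\psi|\le C\sum_k2^{-k}$. So by \eqref{dual}, the function $z\mapsto\int\D_X\psi_z:\mathrm d\mm$ has $L^1$ norm at most $C\eta$. By Lemma~\ref{geom}(b), replacing $4^{-k}\D_X\gamma_k$ by $(\D_Y\gamma)_k$ changes this function by at most $C\varepsilon_02^{-k}$ in $L^1$. After this replacement the contribution of $\mu I$ telescopes. Hence
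\begin{equation}\label{repr}
 \|P_{k_0}\mu-P_0\mu+T\mm^\circ\|_{L^1}\le C(\eta+\varepsilon_0).
\end{equation}

\medskip\noindent\textbf{Step 3: the contradiction.}
Let $O:=\bigcup_jB(z_j,r_j/\eta)$. Outside $O$, only $\mm_0$ contributes to $P_{k_0}\mu$, so $\|P_{k_0}\mu\|_{L^1(O^c)}\le C\eta$. Define
\[
 \nu:=\mm_0^\circ+\sum_{j\ge1}M_j^\circ\dirac_{z_j}.
\]
By \eqref{dual}, $|\nu|(\R^N)\le\eta$. Since $\mm^\circ-\nu=\sum_{j\ge1}\int(\dirac_y-\dirac_{z_j})\,\mm_j^\circ(\mathrm dy)$, Lemma~\ref{CZ}(a) gives $\|T(\mm^\circ-\nu)\|_{L^1(O^c)}\le C\eta$. Thus \eqref{repr} yields
\[
 \|P_0\mu-T\nu\|_{L^1(O^c)}\le C(\eta+\varepsilon_0).
\]
We also have $|P_0\mu|\le C$ and $|O|\le\eta$. The inequality $|x|\le|xy|^{1/2}+|x-y|$ now gives
\[
 \int|P_0\mu|\le\int|P_0\mu|^{1/2}|T\nu|^{1/2}+C(\eta+\varepsilon_0).
\]
On $B(y,\ell)$ we have $|P_0\mu|\le C\mu(B(y,2\ell))$. So by Lemma~\ref{CZ}(b),
\[
 \int_{B(y,\ell)}|P_0\mu|^{1/2}|T\nu|^{1/2}\le C\mu(B(y,2\ell))^{1/2}\,|\nu|(B(y,2\ell))^{1/2}.
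\]
Integrating in $y$ and using the Cauchy--Schwarz inequality, we get $\int|P_0\mu|\le C(\sqrt\eta+\varepsilon_0)$. But $\int P_0\mu=(1+O(\varepsilon_0))/(m+1)$. This is impossible for small $\eta$ and $\varepsilon_0$.
\end{proof}

From now on, $\eta$ and $\varepsilon_0$ are fixed.

\subsection{Iteration}\label{ss:iter}

\begin{proposition}\label{sets}
There are $\epsilon,\kappa\in(0,1)$ with the following property. For every flat $X$, every integer $k\ge0$ and every compact $E$ with $|E|<\epsilon^k$, there is $\varphi\in C_c^\infty(\R^N)$ such that
\[
 |\varphi|+|\nabla_X\varphi|\le1,\quad I+\D_X\varphi\succeq0\quad\text{in }\R^N,\qquad
 \cM(I+\D_X\varphi)\ge(1+\kappa)^k\quad\text{on }E.
\]
\end{proposition}

\begin{proof}
Put $t:=\eta/16$ and $\kappa:=\eta^2/64$. We will choose a small $\rho\le\sigma_0$ first and $\epsilon$ afterwards. We argue by induction on $k$, for all flat systems at once. For $k=0$, or for empty $E$, take $\varphi=0$. Assume the claim for $k$, and let $|E|<\epsilon^{k+1}$.

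\medskip\noindent\textbf{Step 1: the first correction.}
If $\epsilon^{1/2}\le c_\eta$, Lemma~\ref{cover} applies with $\tau=\epsilon^{k+1/2}$. Let $B_j,\chi_j$ be the resulting balls and cutoffs, and let $\psi,H_j$ be given by Lemma~\ref{one}. Define
\[
 S_j:=I+t\big(\tfrac\eta2I+H_j\big).
\]
The eigenvalues of $S_j-I$ have mean $2\kappa$ and modulus at most $2t$. Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, we get $\log\cM(S_j)\ge2\kappa-4t^2=\kappa$. Moreover, $I+t\D_X\psi$ dominates $S_j+2\kappa I$ in $B_j$, and it dominates $2\kappa I$ everywhere. Therefore
\begin{equation}\label{gain}
 \cM(S_j)\ge1+\kappa,\qquad I+t\D_X\psi\succeq\sum_j\chi_jS_j+2\kappa I .
\end{equation}

\medskip\noindent\textbf{Step 2: renormalization.}
Let $g_j:=\rho r_jS_j^{-1/2}$. By Lemma~\ref{renorm}, $X^{g_j}$ is flat. The volume of $E\cap\overline B_j$ for this system is at most
\[
 C(\rho r_j)^{-Q}\tau(2r_j/\eta)^Q\le C\rho^{-Q}\epsilon^{k+1/2}<\epsilon^k,
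\]
provided that $\epsilon$ is small in terms of $\rho$. Apply the induction hypothesis to $X^{g_j}$ and $E\cap\overline B_j$. Call the resulting function $\widetilde\varphi_j$, and put $\varphi_j:=(\rho r_j)^2\widetilde\varphi_j$. Then $|\varphi_j|\le(\rho r_j)^2$, $|\nabla_X\varphi_j|\le2\rho r_j$, and
\[
 S_j+\D_X\varphi_j=S_j^{1/2}\big(I+\D_{X^{g_j}}\widetilde\varphi_j\big)S_j^{1/2}\succeq0 .
\]
In particular, $\cM(S_j+\D_X\varphi_j)\ge(1+\kappa)^{k+1}$ on $E\cap B_j$.

\medskip\noindent\textbf{Step 3: gluing.}
Set $\varphi:=t\psi+\sum_j\chi_j\varphi_j$. By the bounds on $\chi_j$ and the bounded overlap,
\[
 |\varphi|+|\nabla_X\varphi|\le t+C\rho,\qquad
 \sum_j|\D_X(\chi_j\varphi_j)-\chi_j\D_X\varphi_j|\le C\rho,
\]
where $C$ does not depend on $\rho$, $\epsilon$ or $k$. Fix $\rho$ with $C\rho\le2\kappa$. Then $|\varphi|+|\nabla_X\varphi|\le1$, and by \eqref{gain},
\[
 I+\D_X\varphi\succeq\sum_j\chi_j(S_j+\D_X\varphi_j)\succeq0 .
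\]
Since $\sum_j\chi_j=1$ on $E$, the concavity of $\cM$ completes the induction.
\end{proof}

\begin{theorem}\label{flatMA}
There are $p=p(m,s)\ge Q$ and $C=C(m,s)$ such that, for every flat $X$ and every $f\in C_c(\R^N)$, some $\varphi\in C_c^\infty(\R^N)$ satisfies \eqref{MA} with $K=\Omega=\R^N$ and $F=C\|f\|_{L^p}$.
\end{theorem}

\begin{proof}
Put $\beta:=(1+\kappa)^{1/2}$ and choose $p\ge Q$ with $\beta^{-p}\le\epsilon$. By homogeneity, assume $\|f\|_{L^p}=\frac12$. The compact sets $E_k:=\{|f|\ge\beta^k\}$ satisfy $|E_k|<\epsilon^k$. Let $\varphi_k$ be given by Proposition~\ref{sets}, with $\varphi_k=0$ if $k=0$ or $E_k=\varnothing$, and put
\[
 \varphi:=(1-\beta^{-1})\sum_{k\ge0}\beta^{-k}\varphi_k .
\]
This is a convex combination with finitely many nonzero terms. At a given point, let $k\ge0$ be the least integer with $|f|<\beta^{k+1}$. Keeping only the $k$th term, we get $\cM(I+\D_X\varphi)\ge(1-\beta^{-1})\beta^k\ge c|f|$. So $\varphi/c$ has the required properties.
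\end{proof}

\subsection{Proof of Theorem \ref{krylov}}

(i) Fix $x_0\in K$ and a lifting as in Lemma~\ref{lift}. Choose a nonnegative $\vartheta\in C_c^\infty(U\times U')$ with $\int\vartheta(x,x')\dd x'=1$ for $x$ in a neighborhood $U_0$ of $x_0$. Apply Theorem~\ref{flatMA} to $f(x)$ times a cutoff equal to $1$ on the support of $\vartheta$. This gives $\widetilde\varphi$ and $\widetilde F\le C\|f\|_{L^p(\Omega)}$. Define
\[
 \varphi(x):=\sigma^2\int\vartheta\widetilde\varphi\dd x' .
\]
For smooth $\psi$ and any $\omega\in C_c^\infty(U\times U')$, \eqref{lifted} and integration by parts give
\[
 X_i^\sigma\int\omega\psi\dd x'=\int\omega\widetilde X_i\psi\dd x'
 +\int\Big(X_i^\sigma\omega+\sum_l\partial_{x'_l}(c_{il}\omega)\Big)\psi\dd x' .
\]
Using this identity twice, we find
\[
 |\varphi|+|\nabla_X\varphi|\le C\widetilde F,\qquad
 C\widetilde FI+\D_X\varphi\succeq\int\vartheta\,(\widetilde FI+\D_{\widetilde X}\widetilde\varphi)\dd x'\succeq0 .
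\]
By Jensen's inequality, $\cM(C\widetilde FI+\D_X\varphi)\ge|f|$ in $U_0$. Cover $K$ by finitely many such neighborhoods and add the corresponding functions. This proves \eqref{MA}.

(ii) For $a\succeq0$ and $S\succeq0$, the arithmetic--geometric mean inequality gives $\diag(1,a):S\ge(\det a)^{1/(m+1)}\cM(S)$. Hence \eqref{MA} implies
\begin{equation}\label{amgm}
 \cL_{a,b,0}\varphi\ge(\det a)^{\frac1{m+1}}|f|\1_K-F(1+\tr a+|b|)\qquad\text{in }\Omega .
\end{equation}
Apply this with a compact neighborhood of $K$ in place of $K$, and use optional stopping along a localizing sequence. This proves (ii) for continuous $f$ supported in that neighborhood. The left side of (ii) is the integral of $f$ against a measure, so the estimate extends to Borel $f$ vanishing outside $K$. \qed

\medskip
Under \eqref{ell}, multiplying $\varphi$ by $\lambda^{-m/(m+1)}$ and using \eqref{amgm} gives a smooth function, again called $\varphi$, with
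\begin{equation}\label{barrier}
 |\varphi|\le F,\qquad \cP^-\varphi\ge|f|-F\quad\text{on }K,\qquad F=C\|f\|_{L^p}.
\end{equation}
For a flat system and $f\in C_c(\R^N)$, this holds with $K=\R^N$ and $C=C(\Theta,\hbar)$.

\begin{remark}\label{rem:abp}
Let $D\subset K$ be open, and suppose that $\cP^-\psi\ge1$ in $D$ for some smooth $\psi$. One can take $\psi=t$ for \eqref{kin}, and an exponential of a horizontal coordinate in a Carnot group. If $u\in C(\overline D)$ satisfies $\cP^+u\ge-|f|$ in the viscosity sense, then $u+\varphi+F'\psi$ has no interior maximum for $F'>F$. This gives the ABP estimate
\[
 \sup_Du\le\sup_{\partial D}u+C\|f\|_{L^p}.
\]
For left-invariant systems such as \eqref{kin}, one can add barriers over translates of a fixed neighborhood with bounded overlap. Then the constant in Theorem~\ref{krylov} does not depend on $K$. In particular, the Krylov estimate of \cite[Section~2]{HZ} holds with $p$ depending only on $d$.
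\end{remark}

\section{Harnack inequalities for flat systems}\label{sec:harnack}

In this section $X$ is flat, $\hbar=1$, solutions are understood in the viscosity sense, and constants depend only on $\Theta$. The source is zero unless one is mentioned. We will use two reductions.

\emph{Scaling.} For $\sigma\le1$, a supersolution for $X$ with source $f$ is a supersolution for $X^\sigma$ with source $\sigma^2f$. The new source has norm $\sigma^{2-Q/p}\|f\|_{L^p}\le\sigma\|f\|_{L^p}$ for the volume of $X^\sigma$.

\emph{Removing the source.} Let $u\ge0$ be a supersolution with source $f$, and let $\varphi$ satisfy \eqref{barrier}. Since $\cP^-$ is superadditive, $\widehat u:=u-\varphi+2F$ satisfies
\begin{equation}\label{remove}
 u+F\le\widehat u\le u+3F,\qquad \cP^-\widehat u\le\hbar u+F\le\hbar\widehat u
\end{equation}
in the interior of $K$. This reduction applies to any system satisfying \eqref{H} and any $\hbar\ge1$.

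\subsection{Weak Harnack inequality}

\begin{lemma}[Critical-density estimate]\label{density}
Let $r\le c_0$, and let $v\le1$ be upper semicontinuous in $B=B(z,r)$. Suppose that $\cP^+v\ge-1-|f|$ in the viscosity sense at the points where $v>0$. Then
\[
 v(z)\le C\big(r^{-Q}|\{v>0\}\cap B|\big)^{1/p}+Cr\|f\|_{L^p(B)} .
\]
Consequently, there is $\mu_0>0$ such that, for every nonnegative supersolution $u$ in $B$ and every $t>0$,
\begin{equation}\label{growth}
 |\{u\le t\}\cap B(z,r)|\le\mu_0r^Q\quad\Longrightarrow\quad u\ge t/2\ \text{ in }B(z,r/2).
\end{equation}
\end{lemma}

\begin{proof}
After replacing $X$ by $X^r$, the ball has radius $1$. We may assume $v(z)>0$. Take $h\in C_c^\infty(\frac12\B)$ with $0\le h\le1=h(0)$, and put
\[
 \vartheta:=h^1(z,\cdot),\qquad \Sigma:=\Phi_{z,1}(\tfrac12\overline\B),\qquad E:=\Sigma\cap\{v\ge v(z)/2\}.
\]
The sets $\Sigma$ and $E$ are compact, and $\cP^-\vartheta\ge-C_0$. Let $f_1\in C_c(\R^N)$ majorize $(C_0+3)\1_E+|f|\1_\Sigma$, and let $\varphi,F$ be given by \eqref{barrier} for $f_1$. We claim that $v(z)\le4F$. Taking the infimum over $f_1$ then proves the first assertion.

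Suppose that $v(z)>4F$, so that $F<1$. Let $y$ maximize $v+\vartheta+\varphi$ on $\Sigma$. Then $v(y)+\vartheta(y)>1+v(z)/2$. Hence $y\in E$ and $\vartheta(y)>0$, so $y$ is interior to $\Sigma$. The viscosity inequality at $y$ gives
\[
 1+|f|\ge\cP^-(\vartheta+\varphi)\ge-C_0+(C_0+3)+|f|-F,
\]
a contradiction. For \eqref{growth}, apply the first assertion to $v=1-u/t$ on balls of radius $r/2$.
\end{proof}

Let $\mathfrak i\subset\g$ be the ideal generated by $Y_0$.

\begin{lemma}[Double-ball estimate]\label{double}
There are $w\in\mathfrak i\cap\frac14\B$, $\theta\in(0,c_0/2]$, $R_0\in(0,c_0/3]$ and $C_1>1$ with the following property. For $r\le R_0$, put
\[
 V_{z,r}:=B(\Phi_{z,r}(w),\theta r)\subset B(z,r).
\]
Then every nonnegative supersolution $u$ in $B(z,r)$ satisfies
\[
 \inf_{B(y,\theta^2r/4)}u\le C_1\inf_{V_{z,r}}u\qquad\text{for all }y\in B(z,\theta r).
\]
\end{lemma}

\begin{proof}
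We first work on $G$ with the system $Y$. By Krener's theorem \cite{Krener}, the bracket condition implies that the points reached from $0$ by admissible paths in $\B$ contain a nonempty open set. We have $G=\exp(\mathfrak i)\,G'$, where $G'$ is the subgroup generated by the flows of $Y_1,\dots,Y_m$. Appending fixed arcs of these fields, we obtain an open set $O$ that meets $\mathfrak i$ and whose points are reached within a bounded set.

Choose $w\in\mathfrak i$ with $w^{-1}\in O$. If $\xi$ is near $w$ and $\xi'$ is near $0$, then $\xi^{-1}\xi'\in O$. So, by left translation, an admissible path leads from $\xi$ to $\xi'$. After a dilation, we may assume that $|w|<\frac14$ and that such a path exists within $\B$ whenever $|\xi-w|,|\xi'|\le\theta/c_0$, for some $\theta\le c_0/2$.

If no $R_0$ and $C_1$ work, there are flat systems, radii $r_k\to0$, points $z_k,y_k$ and supersolutions $u_k\ge0$ with $u_k\ge1$ in $B(y_k,\theta^2r_k/4)$ and $\inf_{V_{z_k,r_k}}u_k\to0$. Pull them back to $\B$ by $\Phi_{z_k,r_k}$. By \eqref{flat}, the rescaled systems converge to $Y$ in $C^1(\B)$. By Lemma~\ref{geom}(c), along a subsequence, $u_k\ge1$ on a fixed neighborhood of a point $\xi'$, and $u_k(\xi_k)\to0$ for some $\xi_k\to\xi$, where $|\xi-w|,|\xi'|\le\theta/c_0$. This contradicts Proposition~\ref{SMP}.
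\end{proof}

\begin{theorem}[Weak Harnack inequality]\label{weak}
There is $p_0\in(0,1)$ such that, for $R\le R_0$, every nonnegative supersolution $u$ in $B(z_0,2R)$ with source $f$ satisfies
\[
 \Big(R^{-Q}\int_{B(z_0,\theta R/4)}u^{p_0}\Big)^{1/p_0}\le C\Big(\inf_{V_{z_0,R}}u+R\|f\|_{L^p(B(z_0,2R))}\Big).
\]
\end{theorem}

\begin{proof}
By scaling, take $R=R_0$. After cutting off $f$ and using \eqref{remove}, we may assume that $u$ is a supersolution in $B(z_0,R)$ with zero source. By homogeneity, it suffices to bound the left side when $\inf_{V_{z_0,R}}u\le1$. Put $M:=4C_1$ and $r_j:=(\theta/2)^jR$.

\medskip\noindent\textbf{Step 1.}
Let $k\ge1$, $z\in B(z_0,\theta R/2)$ and $u(z)>M^{k+1}$. We show that, for some $r\le r_{k+1}$,
\begin{equation}\label{hole}
 |B(z,r)\cap\{M^k<u\le M^{k+1}\}|\ge\mu_0\theta^Qr^Q .
\end{equation}
Put $V_0:=V_{z_0,R}$ and $V_j:=V_{z,r_j}$ for $j\ge1$, and let $\frac12V_j$ be the concentric ball of half the radius. Lemma~\ref{double} gives
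\begin{equation}\label{chain}
 \inf_{\frac12V_{j+1}}u\le C_1\inf_{V_j}u,\qquad j\ge0 .
\end{equation}
Call $V_j$ \emph{full} if $|\{u\le M^{k+1}\}\cap V_j|\le\mu_0(\theta r_j)^Q$. By lower semicontinuity, $V_j$ is full for large $j$. Let $j\ge1$ be the least such index. By \eqref{growth} and \eqref{chain},
\[
 \inf_{V_{j-1}}u\ge\frac{M^{k+1}}{2C_1}>M^k,\qquad 1\ge\inf_{V_0}u\ge\frac{M^{k+1}}{2C_1^j}.
\]
The second inequality forces $j\ge k+2$. Since $V_{j-1}\subset B(z,r_{j-1})$ is not full, \eqref{hole} holds with $r=r_{j-1}$.

\medskip\noindent\textbf{Step 2.}
For $k\ge1$, let
\[
 U_k:=B\Big(z_0,\frac{\theta R}4+\sum_{j>k}r_j\Big)\subset B(z_0,\theta R/2),\qquad A_k:=|U_k\cap\{u>M^k\}| .
\]
For $z\in U_{k+1}$, the ball in \eqref{hole} lies in $U_k$. Vitali's lemma therefore gives
\[
 A_{k+1}\le C|U_k\cap\{M^k<u\le M^{k+1}\}|\le C(A_k-A_{k+1}).
\]
Thus $A_{k+1}\le\frac C{C+1}A_k$. It remains to choose $p_0$ with $M^{p_0}\frac C{C+1}<1$ and to sum over the level sets.
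\end{proof}

\subsection{Strong Harnack inequality}

\begin{theorem}\label{strong}
For $R\le R_0$, every nonnegative solution $u$ in $B(z_0,2R)$ with source $f$ satisfies
\[
 \sup_{B(z_0,\theta R/8)}u\le C\Big(\inf_{V_{z_0,R}}u+R\|f\|_{L^p(B(z_0,2R))}\Big).
\]
\end{theorem}

\begin{proof}
Put $\varrho:=(\theta R/4-\sd(z_0,\cdot))_+$, and let $z$ maximize $\varrho^{Q/p_0}u$. We may assume that the maximum $S$ is positive. Set $r:=\varrho(z)/2$ and $H:=2^{Q/p_0}$. Then $u\le Hu(z)$ in $B(z,r)$. Lemma~\ref{density}, applied to $v=(u-u(z)/2)/(Hu(z))$, gives
\[
 \frac1{2H}\le C\big(r^{-Q}|\{u>u(z)/2\}\cap B(z,r)|\big)^{1/p}+\frac{Cr\|f\|_{L^p}}{u(z)} .
\]
So either $u(z)\le CR\|f\|_{L^p}$, or $r^Qu(z)^{p_0}\le C\int_{B(z_0,\theta R/4)}u^{p_0}$. In both cases, Theorem~\ref{weak} bounds $R^{-Q/p_0}S$ by the right side of the assertion.
\end{proof}

\subsection{H\"older regularity}

\begin{theorem}\label{holder}
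There is $\alpha_0\in(0,1)$ such that, for $r\le R\le R_0$, every bounded solution $u$ in $B(y,R)$ with source $f$ satisfies
\[
 \osc_{B(y,r)}u\le C(r/R)^{\alpha_0}A,\qquad A:=\|u\|_{L^\infty(B(y,R))}+\|f\|_{L^p(B(y,R))}.
\]
\end{theorem}

\begin{proof}
Let $3r\le R$ and $z:=\Phi_{y,r}(-w)$. Then $V_{z,r}=B(y,\theta r)$ and $B(z,2r)\subset B(y,3r)$. The functions $\sup_{B(y,3r)}u-u$ and $u-\inf_{B(y,3r)}u$ are nonnegative solutions in $B(y,3r)$ with source $|f|+\|u\|_{L^\infty}$. Apply Theorem~\ref{strong} to both and add the results:
\[
 \osc_{B(y,3r)}u\le C\big(\osc_{B(y,3r)}u-\osc_{B(y,\theta r)}u+rA\big).
\]
Hence $\osc_{B(y,\theta r)}u\le(1-C^{-1})\osc_{B(y,3r)}u+rA$, and iteration completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We may assume $\hbar\ge1$. We first treat viscosity solutions. Given $x_0\in\Omega$, take a lifting as in Lemma~\ref{lift} with $\sigma\le1/\hbar$, and let $\pi(x,x'):=x$ and $z_0:=(x_0,0)$. By Lemma~\ref{visc}, if $u$ is a supersolution with source $f$, then $u\circ\pi$ is a supersolution for $\widetilde X$ with $\hbar=1$ and source $f\circ\pi$. So the results of Section~\ref{sec:harnack} apply to $u\circ\pi$ on small balls near $z_0$.

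\medskip
(i) and (ii). Fix $x\in K_-$ and $x_0\in K_+$. Choose $R\le R_0$ so small that $B(z_0,2R)$ lies in $U\times U'$ and projects into $\cA(x)$. The set $V:=\pi(V_{z_0,R})$ is open. Theorems~\ref{weak} and~\ref{strong} give a neighborhood $U_0$ of $x_0$ such that
\begin{equation}\label{local}
 \Big(\int_{U_0}u^{p_0}\Big)^{1/p_0}\le C\Big(\inf_Vu+\|f\|_{L^p(\Omega)}\Big),
\end{equation}
with $\sup_{U_0}u$ on the left when $u$ is a solution.

Some admissible path leads from $x$ into $V$. Choose an open set $\Omega'\Subset\Omega$ containing this path and $V$. By Proposition~\ref{SMP}, there are a neighborhood $W$ of $x$ and a constant $C$ such that $\inf_V\widehat u\le C\inf_W\widehat u$ for all nonnegative supersolutions $\widehat u$ in $\Omega'$ with zero source. By \eqref{remove},
\begin{equation}\label{link}
 \inf_Vu\le C\Big(\inf_Wu+\|f\|_{L^p(\Omega)}\Big).
\end{equation}
Now cover $K_-\times K_+$ by finitely many sets $W\times U_0$, and combine \eqref{local} and \eqref{link}.

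\medskip
(iii). By Lemma~\ref{geom}(c), $\sd((x,0),(y,0))\le C|x-y|^{1/s}$ for $x,y$ near $x_0$. Theorem~\ref{holder} and a finite covering of $K$ give the claim with $\alpha=\alpha_0/s$.

\medskip
(iv). Since $X_0=0$, we have $X_v=0$ for $v\in\mathfrak i$. Hence the center of $V_{z,R}$ projects to $\pi(z)$. Let $z=(y,0)$ with $y$ near $x_0$, and let $R$ be small. Lifting horizontal paths shows that $B_{\rm cc}(y,cR)\subset\pi(B(z,\theta R/8))$. The Carnot--Carath\'eodory distance is locally equivalent to the control distance defined with all weighted commutators \cite[Theorem~4]{NSW}, so $\pi(B(z,2R))\subset B_{\rm cc}(y,CR)$. Theorem~\ref{strong} therefore gives
\[
 \sup_{B_{\rm cc}(y,cr)}u\le C\big(u(y)+\|f\|_{L^p}\big)
\]
for nonnegative solutions in $B_{\rm cc}(y,r/2)$, uniformly for small $r$ and for $y$ near $K$. Any two points of $B_{\rm cc}(x,r)$ are joined inside this ball by a horizontal path of length less than $2r$. A bounded number of applications along such a path proves (iv).

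\medskip
Finally, let $u$ be a strong supersolution or solution. Each argument above takes place in a relatively compact subdomain $\Omega'$. Let $u_k$ be the smooth approximations there, shifted by constants tending to $0$ so that they are nonnegative if $u$ is. Put $f_k:=(\cP^-u_k-\hbar|u_k|)_+$. For solutions, replace $f_k$ by its maximum with $(-\cP^+u_k-\hbar|u_k|)_+$. Then $u_k$ is a viscosity supersolution or solution with the continuous source $f_k$, and $\limsup_k\|f_k\|_{L^p(\Omega')}\le\|f\|_{L^p(\Omega)}$. Letting $k\to\infty$ completes the proof. \qed

\section{Proof of Theorem \ref{lower}}\label{sec:lower}

In this section $p':=p/(p-1)$. Both systems are left invariant on a homogeneous group $\R^3$ with Lebesgue measure as Haar measure, and $\delta_r$ and $Q$ now refer to that group. In the kinetic case, $\Sy$ is the space of diagonal $2\times2$ matrices and $\D:=\diag(X_0,\partial_v^2)$. In the Heisenberg case, we let $\Sy$ be the space of all symmetric $2\times2$ matrices and $\D:=\nabla_X^2$.

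\subsection{Superposition of adjoint solutions}

Call $\nn\in C_c^\infty(\R^3;\Sy)$ a \emph{null field} if $\int\nn:\D\varphi=0$ for all smooth $\varphi$. Then $\int\nn=0$, since $\D\varphi$ can be any constant matrix. Left translations and dilations preserve null fields. So does the map
\begin{equation}\label{action}
 \nn\longmapsto g\,(\nn\circ T_g^{-1})\,g^\top .
\end{equation}
Here $T_g(t,x,v)=(g_0^2t,g_0^2g_1x,g_1v)$ for $g=\diag(g_0,g_1)\succ0$ in the kinetic case. In the Heisenberg case, $g$ is any invertible matrix and $T_g$ acts by $g$ on $(x_1,x_2)$ and by $\det g$ on $x_3$. Given a null field, define for $M\succ0$
\[
 \cG\Psi(M):=\int\frac{\mathrm d^2}{\mathrm d\epsilon^2}\Big|_{\epsilon=0}\Psi\big(M+\epsilon M^{1/2}\nn(z)M^{1/2}\big)\dd z .
\]

\begin{lemma}\label{obstruction}
Let $\cK\ni I$ be an open cone in $\Sy$ consisting of positive definite matrices with bounded condition number. Let $H$ be homogeneous of degree zero and smooth on $\overline\cK\setminus\{0\}$, with $0<H\le1$ in $\cK$ and $H=0$ on $\partial\cK\setminus\{0\}$. Suppose that, for some null field and some $c>0$,
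\[
 \Psi:=(\det)^{p'/2}H\qquad\text{satisfies}\qquad \cG\Psi\ge c\Psi\quad\text{in }\cK .
\]
Then the conclusion of Theorem~\ref{lower} holds.
\end{lemma}

\begin{proof}
\textbf{Step 1.}
Fix a Euclidean ball $U\Subset D$. Let $\mathcal F$ be the set of smooth maps $\mm:\R^3\to\cK$ such that $\mm-I$ is a null field supported in $U$. We claim that
\begin{equation}\label{unbounded}
 \sup_{\mm\in\mathcal F}\int_U(\det\mm)^{p'/2}=\infty .
\end{equation}
For $M\in\cK$, put $\epsilon_M:=c_1H(M)$ with $c_1$ small. Along the segment from $M$ to $M+\epsilon_MM^{1/2}\nn(z)M^{1/2}$, the function $H$ changes by at most $H(M)/2$, so the segment stays in $\cK$. Since $\int\nn=0$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{aligned}
 \int\big[\Psi(M+\epsilon_MM^{1/2}\nn M^{1/2})-\Psi(M)\big]\dd z
 &\ge(\det M)^{p'/2}\big(\tfrac c2\epsilon_M^2H(M)-C\epsilon_M^3\big)\\
 &\ge c_2(\det M)^{p'/2}H(M)^3 .
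\end{aligned}
\end{equation}
Define the null field $\nn_M:=\epsilon_MM^{1/2}(\nn\circ T_g^{-1})M^{1/2}$, where $g=M^{1/2}/(\det M)^{1/4}$. These $g$ lie in a compact set of invertible matrices. So all $\nn_M$ are supported in one homogeneous ball $B$, and the Jacobians of $T_g$ are bounded below.

Let $\mm\in\mathcal F$. For small $r$, choose a maximal disjoint family of balls $z_j\delta_rB\subset U$, and put
\[
 \mm_r(z):=\mm(z)+\sum_j\nn_{\mm(z_j)}\big(\delta_r^{-1}(z_j^{-1}z)\big).
\]
The map $\mm$ is uniformly continuous and has compact range in $\cK$, so $\mm_r\in\mathcal F$ for small $r$. Fixed enlargements of the balls cover $U$ up to a thin boundary layer. Thus \eqref{taylor} yields
\[
 \liminf_{r\to0}\int_U\Psi(\mm_r)\ge\int_U\Psi(\mm)+c_3\int_U(\det\mm)^{p'/2}H(\mm)^3,
\]
with $c_3$ independent of $\mm$. If the supremum in \eqref{unbounded} were a finite number $A$, H\"older's inequality would bound the last integral below by $A^{-2}(\int_U\Psi(\mm))^3$. Starting from $\mm=I$ and iterating, we would make $\int_U\Psi(\mm)$ larger than $A$. This is impossible because $H\le1$, so \eqref{unbounded} holds.

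\medskip\noindent\textbf{Step 2.}
For $\mm\in\mathcal F$, let $\rho:=\mm_{11}$, which is comparable to $(\det\mm)^{1/2}$. Put $a:=\mm_{22}/\rho$ in the kinetic case and $a:=\mm/\rho$ in the Heisenberg case. Then $a$ is smooth, equals $I$ outside $U$, and has ellipticity bounds depending only on $\cK$. Moreover, $\rho\,\cL_{a,0,0}u=\mm:\D u$. By \eqref{unbounded}, we can choose $\mm$ and $0\le f\in C_c^\infty(U)$ with $\|f\|_{L^p}=1$ and $\int f\rho$ as large as we wish.

Let $Z$ be the diffusion generated by $\cL_{a,0,0}$, and let $\tau$ be its exit time from a ball containing $\overline D$. The bounded function $u(z):=\E_z\int_0^\tau f(Z_t)\dd t$ solves $\cL_{a,0,0}u=-f$ in that ball, and it is smooth there by H\"ormander's theorem. Fix $\chi\in C_c^\infty(D)$ equal to $1$ on $U$. Since $\mm-I$ is a null field,
\[
 \int f\rho=-\int\chi\,\mm:\D u=-\int\chi\tr\D u\le C_\chi\sup_Du .
\]
So $\sup_Du$ is as large as we wish.

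It remains to choose $U$ so that $\sup_{\partial D}u\le\frac12\sup_Du$. Let $\Gamma\ge0$ be the fundamental solution of $-\tr\D$ with a pole in $D$. It is unbounded near the pole, so we may take $U$ on which $\Gamma>1+2\sup_{\partial D}\Gamma$. Until it reaches $\overline U$, the process $Z$ has generator $\tr\D$, and $\Gamma(Z_t)$ is a supermartingale. Hence, starting from $\partial D$, it reaches $\overline U$ with probability at most $\frac12$. The strong Markov property gives the required inequality.
\end{proof}

\subsection{The kinetic case}

Here $\nn=\diag(n_0,n_1)$ is a null field exactly when $X_0n_0=\partial_v^2n_1$. We first construct null fields whose correlation
\[
 \gamma:=\frac{\langle n_0,n_1\rangle}{\|n_0\|_{L^2}\|n_1\|_{L^2}}
\]
is arbitrarily close to $\frac23$.

Let $F(y):=\operatorname{Ai}(4^{-1/3}y)$, so that $F''=yF/4$, and let $\omega(\xi):=\xi F(\xi^2)-2F'(\xi^2)$. This Schwartz function, a solution of the eigenvalue problem of Bender and Wang \cite{BW}, satisfies
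\[
 \omega'=F(\xi^2)-\xi^2\omega,\qquad \omega''=(\xi^4-3\xi)\omega .
\]
Put $J:=\int\xi\omega^2=-\langle\omega',\xi^2\omega\rangle$. Testing the second equation with $\omega$ and with $\xi\omega'$ gives
\[
 \|\omega'\|^2+\|\xi^2\omega\|^2=3J,\qquad \|\omega'\|^2=5\|\xi^2\omega\|^2-6J .
\]
So $\|\omega'\|^2=\|\xi^2\omega\|^2=\frac32J$. Define $A(v)$ and $B(v)$ through their Fourier transforms:
\[
 \widehat A:=\omega'+\tfrac32\xi^2\omega,\qquad \widehat B:=\xi^2\omega+\tfrac32\omega' .
\]
Then $\widehat A'=\xi^2\widehat B$, that is, $ivA=B''$. Also $\|\widehat A\|^2=\|\widehat B\|^2=\frac{15}8J$ and $\langle\widehat A,\widehat B\rangle=\frac54J$, so the correlation of $A$ and $B$ is $\frac23$. Cut off $B$ far from the origin and redefine $A:=B''/(iv)$. This makes $A,B\in C_c^\infty(\R)$ and changes them arbitrarily little in $L^2$.

For $h\in C_c^\infty(\R^2_{t,x};\mathbb C)$, put
\begin{align*}
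 n_0&:=\re\big(h_{xx}A+h_{tx}A'+\tfrac12h_{tt}A''\big),\\
 n_1&:=\re\big(-ih_{xxx}B-ih_{txx}B'-\tfrac i2h_{ttx}B''+\tfrac12h_{ttt}A\big).
\end{align*}
Both $X_0n_0$ and $\partial_v^2n_1$ equal the real part of
\[
 h_{xxx}\,vA+h_{txx}(vA)'+\tfrac12h_{ttx}(vA)''+\tfrac12h_{ttt}A'' .
\]
Take $h=-e^{ix}\chi(t/R,x/R)$ with a real cutoff $\chi$, and let $R\to\infty$. The leading terms of $n_0$ and $n_1$ are $\re(e^{ix}A)\chi$ and $\re(e^{ix}B)\chi$. Hence $\gamma$ can be made arbitrarily close to $\frac23$.

By \eqref{action} and multiplication by a constant, we may normalize $\|n_0\|_{L^2}=\|n_1\|_{L^2}=1$. For $M=\diag(\rho,q)$ we then have
\[
 \cG=\rho^2\partial_\rho^2+2\gamma\rho q\,\partial_\rho\partial_q+q^2\partial_q^2 .
\]
For small $\beta>0$, take $\cK:=\{\beta|\log(\rho/q)|<\pi/2\}$ and $H:=\cos(\beta\log(\rho/q))$. Then $\Psi=\re(\rho^{p'/2+i\beta}q^{p'/2-i\beta})$, and
\[
 \cG\Psi=\Big(\frac{1+\gamma}2(p')^2-p'-2(1-\gamma)\beta^2\Big)\Psi .
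\]
If $p<6$, then $p'>\frac65$, and the factor is positive for $\gamma$ near $\frac23$ and small $\beta$. Lemma~\ref{obstruction} proves part (i).

\subsection{The Heisenberg case}

Write $\Delta:=X_1^2+X_2^2$, $T:=[X_1,X_2]=\partial_3$ and $W:=X_1-iX_2$. The field
\[
 \nn=\begin{pmatrix}n_0+n_1&n_2\\n_2&n_0-n_1\end{pmatrix},\qquad \zeta:=n_1+in_2,
\]
is null exactly when $\Delta n_0+\re(W^2\zeta)=0$. Since $\Delta W=W(\Delta-2iT)$, every complex $h\in C_c^\infty(\R^3)$ gives a null field
\[
 n_0=\re(W^2h),\qquad \zeta=-(\Delta-4iT)h .
\]
Let $h_0:=e^{ix_3-(x_1^2+x_2^2)/4}$ and $h_1:=(x_1+ix_2)^2h_0$. Direct calculation gives $Wh_0=0$, $W^2h_1=8h_0$ and $-(\Delta-4iT)h_1=h_1$. Also $\int|h_1|^2=8\int|h_0|^2$ on each plane $\{x_3=\text{const}\}$. Let $h$ be $h_1$ times a wide cutoff in $(x_1,x_2)$ and a much wider one in $x_3$. Then $\|\zeta\|^2/\|n_0\|^2$ is arbitrarily close to $8/32$.

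In \eqref{action}, rotation by $k\pi/4$ multiplies $\zeta$ by $i^k$. Adding disjointly supported translates of the four rotated fields, $k=0,1,2,3$, we obtain $\int n_0\zeta=\int\zeta^2=0$. After normalization, $n_0,n_1,n_2$ are therefore orthogonal in $L^2$, with $\|n_0\|^2=1$ and $\|n_1\|^2=\|n_2\|^2=\gamma$, where $\gamma$ is arbitrarily close to $\frac18$.

The tensor $\int\nn\otimes\nn$ is now invariant under orthogonal conjugation, so $\cG$ commutes with all maps $M\mapsto gMg^\top$. Identify positive matrices modulo scalars with the hyperbolic upper half-plane through $M\mapsto(M_{12}+i\sqrt{\det M})/M_{11}$. An invariant second-order operator on this plane is a combination of the identity and the Laplacian $\Delta_{\rm hyp}$. To find the coefficients, take $H=(\sqrt{\det M}/M_{11})^\beta$, for which $\Delta_{\rm hyp}H=\beta(\beta-1)H$. Expanding $\log\Psi$ at $M=I$ gives
\begin{align*}
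 \cG\Psi(I)&=\int\big[(p'n_0-\beta n_1)^2+\beta(n_0+n_1)^2-(p'+\beta)(n_0^2+|\zeta|^2)\big]\\
 &=(p')^2-(1+2\gamma)p'+\gamma\beta(\beta-1).
\end{align*}
Hence, for every $H$ homogeneous of degree zero,
\[
 \cG\big((\det)^{p'/2}H\big)=(\det)^{p'/2}\big[\big((p')^2-(1+2\gamma)p'\big)H+\gamma\Delta_{\rm hyp}H\big].
\]
Let $\cK$ be the cone over a large hyperbolic disc centered at $I$, and let $H$ be the first Dirichlet eigenfunction of the disc, with maximum $1$. Its eigenvalue tends to $\frac14$ as the radius grows. So Lemma~\ref{obstruction} applies whenever
\[
 (p')^2-\tfrac54p'-\tfrac1{32}>0 .
\]
This means $p'>(5+3\sqrt3)/8$, that is, $p<(7+4\sqrt3)/3$. Part (ii) follows. \qed

\appendix
\section{Auxiliary results}

\subsection{Singular integrals}

We use the notation of Subsection~\ref{ss:one}.

\begin{lemma}\label{CZ}
Let $X$ be flat, let $h\in C_c^\infty(\delta_\ell\B)$ satisfy $\int h=0$, and put $T\nu(z):=\sum_{0\le k<k_0}\int h_k(z,y)\,\nu(\mathrm dy)$. The following hold with $C=C(m,s,h)$.
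\begin{itemize}
\item[(a)] If $\sd(y,y_0)\le r$ and $\eta\le\frac12$, then $\int_{B(y_0,r/\eta)^c}|T(\dirac_y-\dirac_{y_0})|\le C\eta$.
\item[(b)] For every finite measure $\nu$ and every $y$, we have $\int_{B(y,\ell)}|T\nu|^{1/2}\le C|\nu|(B(y,2\ell))^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Only the terms with $2^{-k}\ge r/(2\eta)$ contribute. By Lemma~\ref{geom}(b), the $k$th term has $L^1$ norm at most $Cr2^k$. Summing gives the claim.

(b) Let $S_k$ be the operator with kernel $h_k$. Since $\int h=0$, we have $|S_k1|+|S_k^*1|\le C2^{-k}$. For $k\le l$, the kernel of $S_kS_l^*$ is
\[
 \int\big(h_k(z,y)-h_k(z,z')\big)h_l(z',y)\dd y+h_k(z,z')S_l1(z').
\]
It is bounded by $C2^{kQ}2^{k-l}$ and vanishes for $\sd(z,z')\ge c_02^{-k}$. The same holds for $S_k^*S_l$. By Schur's test and the Cotlar--Stein lemma, $T$ is bounded on $L^2$ uniformly in $k_0$.

We may assume that $\nu$ is concentrated on $B(y,2\ell)$ and has total variation $1$. Since the kernel is continuous, approximation and Fatou's lemma reduce the claim to densities of $L^1$ norm at most $1$. Consider the maximal function over balls of radius at most $c_0/5$. The set where it exceeds $t$ has volume at most $C/t$. So for $t$ above a fixed constant, the Calder\'on--Zygmund decomposition at height $t$ involves only small balls, whose volumes are controlled by Lemma~\ref{geom}. The usual argument \cite[Chapter~III]{CW}, based on the $L^2$ bound and on (a) with $\eta=\frac12$, gives $|\{|T\nu|>t\}|\le C/t$ for these $t$. Integrating against $t^{-1/2}\dd t$ and using $|B(y,\ell)|\le C$ proves (b).
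\end{proof}

\subsection{Viscosity supersolutions}

The next two results hold for arbitrary smooth systems.

\begin{lemma}\label{visc}
Let $\widetilde X_i=X_i+\sum_lc_{il}(x,x')\partial_{x'_l}$. If $u$ is a viscosity supersolution for $X$ with source $f$, then $(x,x')\mapsto u(x)$ is one for $\widetilde X$ with source $f(x)$.
\end{lemma}

\begin{proof}
Let $\phi(x,x')$ touch $u(x)$ from below at $(x_0,x_0')$, and put $\phi_\epsilon:=\phi-\epsilon|x'-x_0'|^2$. The function $\phi_\epsilon(x_0,\cdot)$ has a nondegenerate local maximum at $x_0'$. By the implicit function theorem, the local maximum $\psi(x):=\max_{x'}\phi_\epsilon(x,x')$ is smooth near $x_0$. It touches $u$ from below and $\phi_\epsilon$ from above. Hence, at the contact point,
\[
 \cP^-_{\widetilde X}\phi_\epsilon\le\cP^-_{\widetilde X}\psi=\cP^-_X\psi\le\hbar|u|+|f| .
\]
Now let $\epsilon\to0$.
\end{proof}

\begin{proposition}[Propagation of zeros]\label{SMP}
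Let $X^{(k)}\to X$ in $C^1_{\rm loc}(\Omega)$, and let $u_k\ge0$ be viscosity supersolutions for $X^{(k)}$ with zero source and fixed $\lambda,\Lambda,\hbar$. Suppose that $u_k\ge1$ on a fixed open set that meets $\cA(x)$. Then $\liminf_ku_k(x_k)>0$ whenever $x_k\to x$.
\end{proposition}

\begin{proof}
The lower half-relaxed limit $u$ of $\min\{u_k,1\}$ is a supersolution for $X$ \cite[Section~6]{CIL}, and it equals $1$ on the given open set. It suffices to show that the closed set $F:=\{u=0\}$ is invariant under admissible paths. By Lemma~\ref{visc}, we may replace $X_i$ by $X_i+\partial_{x'_i}$ for $1\le i\le m$. So we assume that $X_1,\dots,X_m$ are linearly independent at each point.

Call a smooth $\phi$ a \emph{test function at $z\in F$} if $\phi(z)=0$ and $\phi\le0$ on $F$ near $z$. The Bony--Brezis theorem \cite{Bony,Redheffer} states that $F$ is invariant under the forward flow of a smooth field $V$ if $V\phi(z)\le0$ for all such pairs $(z,\phi)$.

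Let $\phi$ be a test function at $z$, and let $z_j$ minimize $ju-\phi+|\cdot-z|^4$ on a small closed ball about $z$. The minimum is at most $0$. So every limit point $z'$ lies in $F$ and satisfies $|z'-z|^4\le\phi(z')\le0$. Thus $z_j\to z$ and $ju(z_j)\le\phi(z_j)\to0$. The viscosity inequality at $z_j$ gives, in the limit,
\begin{equation}\label{test}
 \cP^-\phi(z)\le0 .
\end{equation}
For every $A>0$, $\phi+A\phi^2$ is also a test function, so $\cP^-\phi(z)+2A\lambda|\nabla_X\phi(z)|^2\le0$. Hence $\nabla_X\phi(z)=0$. It follows that $F$ is invariant under the flow of $\sum_{i\ge1}\xi_iX_i$ for every $\xi\in\R^m$.

To treat $X_0$, take an affine subspace $\Sigma$ through $z$ complementary to the span of $X_1(z),\dots,X_m(z)$. Define $\widetilde\phi$ near $z$ by
\[
 \widetilde\phi\Big(\exp\Big(\sum_{i\ge1}\xi_iX_i\Big)y\Big):=\phi(y),\qquad y\in\Sigma .
\]
By the invariance just proved, $\widetilde\phi$ is a test function at $z$. It has the same differential as $\phi$ at $z$. It vanishes along the curves $t\mapsto\exp(t\sum_i\xi_iX_i)z$, so $\nabla_X\widetilde\phi(z)=0$ and $\nabla_X^2\widetilde\phi(z)=0$. Now \eqref{test}, applied to $\widetilde\phi$, reads $X_0\phi(z)\le0$. Therefore $F$ is also invariant under the forward flow of $X_0$.
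\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} F. Abedin and G. Tralli, Harnack inequality for a class of Kolmogorov--Fokker--Planck equations in non-divergence form, \emph{Arch. Ration. Mech. Anal.} 233 (2019).

\bibitem{ADHRS} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler and A. Skorobogatova, Higher integrability for measures satisfying a PDE constraint, \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008).

\bibitem{BG} M. Bardi and A. Goffi, New strong maximum and comparison principles for fully nonlinear degenerate elliptic PDEs, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{BW} C. M. Bender and Q. Wang, A class of exactly-solvable eigenvalue problems, \emph{J. Phys. A} 34 (2001).

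\bibitem{Bony} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969).

\bibitem{BBLU} M. Bramanti, L. Brandolini, E. Lanconelli and F. Uguzzoni, Non-divergence equations structured on H\"ormander vector fields: heat kernels and Harnack inequalities, \emph{Mem. Amer. Math. Soc.} 204 (2010).

\bibitem{BBP} M. Bramanti, L. Brandolini and M. Pedroni, On the lifting and approximation theorem for nonsmooth vector fields, \emph{Indiana Univ. Math. J.} 59 (2010); arXiv:1002.1331.

\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Math. 242, Springer, 1971.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

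\bibitem{DGN} D. Danielli, N. Garofalo and D.-M. Nhieu, On the best possible character of the $L^Q$ norm in some a priori estimates for non-divergence form equations in Carnot groups, \emph{Proc. Amer. Math. Soc.} 131 (2003).

\bibitem{DMMPR} G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti and F. Rindler, On the converse of Pansu's theorem, \emph{Arch. Ration. Mech. Anal.} 249 (2025).

\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016).

\bibitem{DGL} G. Di Fazio, C. E. Guti\'errez and E. Lanconelli, Covering theorems, inequalities on metric spaces and applications to PDE's, \emph{Math. Ann.} 341 (2008).

\bibitem{FS} E. B. Fabes and D. W. Stroock, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, \emph{Duke Math. J.} 51 (1984).

\bibitem{Folland} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, \emph{Ark. Mat.} 13 (1975).

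\bibitem{GT} C. E. Guti\'errez and F. Tournier, Harnack inequality for a degenerate elliptic equation, \emph{Comm. Partial Differential Equations} 36 (2011).

\bibitem{HZ} Z. Hao and X. Zhang, Harnack estimates for nondivergence kinetic equations, arXiv:2609.15534 (2026).

\bibitem{Hormander} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967).

\bibitem{KP} A. E. Kogoj and S. Polidoro, Harnack inequality for hypoelliptic second order partial differential operators, \emph{Potential Anal.} 45 (2016).

\bibitem{Krener} A. J. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems, \emph{SIAM J. Control} 12 (1974).

\bibitem{Krylov} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{KS} N. V. Krylov and M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, \emph{Math. USSR-Izv.} 16 (1981).

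\bibitem{LMM} A. Loher, C. Mooney and C. Mouhot, D\"oblin--Fourier cancellation and kinetic Aleksandrov estimates, arXiv:2610.03083 (2026).

\bibitem{six} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre and Y. Zhu, An Aleksandrov estimate for kinetic equations with rough coefficients, arXiv:2610.13921 (2026).

\bibitem{Montanari} A. Montanari, Harnack inequality for a subelliptic PDE in nondivergence form, \emph{Nonlinear Anal.} 109 (2014).

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Balls and metrics defined by vector fields I: basic properties, \emph{Acta Math.} 155 (1985).

\bibitem{Redheffer} R. M. Redheffer, The theorems of Bony and Brezis on flow-invariant sets, \emph{Amer. Math. Monthly} 79 (1972).

\bibitem{RS} L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} 137 (1976).

\bibitem{Silvestre} L. Silvestre, Regularity estimates and open problems in kinetic equations, arXiv:2204.06401 (2022).

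\bibitem{Tralli} G. Tralli, Double ball property for non-divergence horizontally elliptic operators on step two Carnot groups, \emph{Rend. Lincei Mat. Appl.} 23 (2012).

\bibitem{Zhu} Y. Zhu, Stationary kinetic Krylov--Safonov estimates in space dimension one, arXiv:2608.31158 (2026).

\end{thebibliography}

\end{document}
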